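\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{prop}{Proposition}[section]
\DeclareMathOperator{\dv}{div}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\title[Conformally K\"ahler Einstein four-manifolds]{A sharp condition for an Einstein four-manifold to be conformally K\"ahler}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M^4$ be a closed oriented Riemannian manifold whose self-dual Weyl curvature $W^+$ is harmonic, for instance an Einstein manifold. Suppose that the largest eigenvalue of $W^+$ is simple at every point. We prove that $M^4$, or a double cover, is conformal to a K\"ahler surface of positive scalar curvature. This brings theorems of Wu and LeBrun to their optimal form.

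It follows that such Einstein metrics can be classified, and that a conjecture of Fine and Panov holds for Einstein metrics.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

A central task in four-dimensional geometry is to recognize, from curvature alone, the Einstein metrics that are conformal to K\"ahler metrics. On an oriented Riemannian manifold $(M^4,g)$ with scalar curvature $s$, the self-dual Weyl curvature $W^+$ is a trace-free symmetric endomorphism of the rank three bundle $\Lambda^+$. Write $\lambda_1\geq\lambda_2\geq\lambda_3$ for its eigenvalues and $|W^+|^2=\sum\lambda_i^2$. One calls $W^+$ \emph{harmonic} if $\delta W^+=0$; this holds for every Einstein metric. All manifolds below are connected.

A K\"ahler metric has eigenvalues $s/6,-s/12,-s/12$. So if $g$ is conformal to a K\"ahler metric of positive scalar curvature, then $\lambda_1$ is simple everywhere. This paper is about the converse.

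\vspace{2mm}
\noindent
\textbf{Problem.} Let $(M^4,g)$ be closed and oriented, with $\delta W^+=0$. If $\lambda_1>\lambda_2$ everywhere, must $g$ be conformally K\"ahler, up to a double cover?
\vspace{2mm}

The starting point of the subject is a local result.

\vspace{2mm}
\noindent
\textbf{Theorem (Derdzi\'nski \cite{Der83}).} \emph{Suppose that $\delta W^+=0$ and that $W^+$ has at most two distinct eigenvalues at each point. Where $W^+\neq0$, the metric $(24|W^+|^2)^{1/3}g$ is locally K\"ahler, and its K\"ahler form spans the simple eigenspace. If $g$ is Einstein, then $W^+$ vanishes either everywhere or nowhere.}
\vspace{2mm}

Equality of two eigenvalues is a closed condition. LeBrun \cite{LeB15} characterized the conformally K\"ahler Einstein metrics with $s>0$ by an open but nonlocal condition, involving a harmonic $2$-form. An open pointwise condition was then discovered by Wu.

\begin{thm}\emph{(\textbf{Wu \cite{Wu21}})}
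A closed, simply connected, oriented Einstein $4$-manifold with $s>0$ is conformally K\"ahler, compatibly with its orientation, if and only if $\det W^+>0$.
\end{thm}

Wu's condition says that $\lambda_2<0$. LeBrun gave a different proof, which allows $\lambda_2\leq\lambda_1/4$. To our knowledge, this is the best previous result on the Problem.

\begin{thm}\emph{(\textbf{LeBrun \cite{LeB21}})}\label{lebrun}
Let $(M^4,g)$ be closed and oriented, with $\delta W^+=0$. Suppose that at every point
\begin{enumerate}
\item[(i)] $W^+\neq0$;
\item[(ii)] $\det W^+\geq-\frac{5\sqrt2}{21\sqrt{21}}\,|W^+|^3$.
\end{enumerate}
Then, up to a double cover, $g$ is conformal to a K\"ahler metric of positive scalar curvature.
\end{thm}

Our main result answers the Problem affirmatively, with no pinching at all.

\begin{thm}\label{main}
Let $(M^4,g)$ be a closed oriented Riemannian manifold with $\delta W^+=0$.
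\begin{enumerate}
\item[(a)] If $\lambda_1>\lambda_2$ everywhere, then $\lambda_2\equiv\lambda_3$. On $M$ or on a double cover, $h=(6\lambda_1)^{2/3}g$ is a K\"ahler metric with scalar curvature $s_h>0$, and $g=s_h^{-2}h$.
\item[(b)] If $\lambda_2>\lambda_3$ everywhere, then the conformal class of $g$ has negative Yamabe constant.
\end{enumerate}
\end{thm}

\begin{rem}
One always has $|\det W^+|\leq\frac1{3\sqrt6}|W^+|^3$, and the hypothesis of \emph{(a)} is equivalent to
$$\det W^+>-\tfrac1{3\sqrt6}\,|W^+|^3 .$$
This cannot be improved, since equality holds on every K\"ahler--Einstein surface with $s<0$.
\end{rem}

For Einstein metrics, Theorem \ref{main} gives a classification.

\begin{cor}\label{cor1}
For a closed oriented Einstein manifold $(M^4,g)$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\lambda_1$ is a simple eigenvalue everywhere;
\item[(ii)] $s\geq0$, and one of $\lambda_1,\lambda_2,\lambda_3$ is a simple eigenvalue everywhere;
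\item[(iii)] $M$ or a double cover is a del Pezzo surface with its complex orientation, and $g$ is K\"ahler--Einstein, or is homothetic to the Page metric \cite{Pag78} or to the Chen--LeBrun--Weber metric \cite{CLW08}.
\end{enumerate}
\end{cor}

Fine and Panov \cite{FP09} conjectured that $S^4$ and $\overline{\mathbb{CP}}{}^2$ are the only closed $4$-manifolds carrying a positive definite $SO(3)$-connection. For an Einstein metric, the Levi-Civita connection on $\Lambda^+$ is positive definite in their sense exactly when $\det(W^++\frac s{12})>0$. The case where the endomorphism $W^++\frac s{12}$ is positive is known (see \cite{FKP14}). The other possible signature is $(+,-,-)$, which Theorem \ref{lebrun} does not cover when $s<0$.

\begin{cor}\label{cor2}
A closed oriented Einstein $4$-manifold with $\det(W^++\frac s{12})>0$ everywhere is a round $S^4$, or $\overline{\mathbb{CP}}{}^2$ with a Fubini--Study metric.
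\end{cor}

Our method comes from the theory of isoparametric hypersurfaces. Extending work of de Almeida and Brito \cite{dB90}, Tang, Wei and Yan \cite{TWY20} built an $(n-1)$-form from the connection forms of the eigenframe of a Codazzi tensor. Its differential is a curvature term plus a quadratic term. An algebraic inequality gives the latter a sign, and Stokes' formula does the rest; see also \cite{CLZ26}.

We carry this over to the eigenframe of $W^+$, whose structure equations, like the factor $|W^+|^{2/3}$, go back to \cite{Der83}. The new ingredient is a choice of different weights for the three connection forms. These weights cancel the scalar curvature and turn the quadratic term into a sum of squares. They also make the form smooth where $\lambda_2=\lambda_3$, although the eigenframe is singular there.

Theorem \ref{main} leaves out the zeros of $W^+$ and noncompact manifolds. Both can be treated when the inequality on the determinant is uniform.

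\begin{prop}\label{prop1}
Let $(M^4,g)$ be complete and oriented, with $\delta W^+=0$. Suppose that
\begin{enumerate}
\item[(i)] $\det W^+\geq-\kappa|W^+|^3$ for a constant $\kappa<\frac1{3\sqrt6}$;
\item[(ii)] $\int_{B_r}|W^+|^{2/3}=O(r^2)$ as $r\to\infty$, for balls $B_r$ with a fixed center.
\end{enumerate}
Then $\lambda_2\equiv\lambda_3$. If $g$ is Einstein, then either $W^+\equiv0$ or the conclusion of Theorem \ref{main}\emph{(a)} holds.
\end{prop}

Condition (ii) is automatic when $M$ is closed. By Bishop's inequality, it also holds when $g$ is Ricci-flat and $|W^+|=O(r^{-3})$. Ricci-flat ALF manifolds with $\det W^+>0$ were treated in \cite{BGL24}.

Finally, no condition on the eigenvalues of $W^+$ is needed in the presence of a tensor of the kind studied in \cite{TWY20}.

\begin{prop}\label{prop2}
Let $(M^4,g)$ be closed and oriented, with $\delta W^+=0$. If $M$ carries a Codazzi tensor with four distinct eigenvalues at every point, then $g$ is locally conformally flat.
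\end{prop}

In particular, a closed $4$-manifold with harmonic curvature and everywhere distinct Ricci eigenvalues is locally conformally flat.

\section{A fundamental identity}

This section contains the algebra on which all the proofs rest. For $t\in\mathbb R$, put
$$t_i=t-\tfrac{2\pi}3(i-1)\quad(i=1,2,3),\qquad c(t)=\cos2t-\cos t,\qquad c_i=c(t_i).$$
The sums $\sum_i\cos mt_i$ and $\sum_i\sin mt_i$ vanish unless $3$ divides $m$. Hence
\begin{equation}\label{sums}
\sum_ic_i=0,\qquad \sum_ic_i\cos t_i=-\tfrac32(1-\cos3t).
\end{equation}
Given vectors $X_1,X_2,X_3$ in a Euclidean space, define
\begin{equation}\label{ABG}
A=\sum_i\sin t_i\,X_i,\qquad B=\sum_i\sin2t_i\,X_i,\qquad G=\sum_i\sin^2t_i\,X_i .
\end{equation}

\begin{lem}\label{lem1}
The quantity
$$L:=-\sum_i\ip{\tfrac43c_iG+c'(t_i)B}{X_i}+2\sum_{i<j}(c_i+c_j)\ip{X_i}{X_j}$$
satisfies
\begin{equation}\label{L}
L=\tfrac34|A-B|^2+\tfrac7{12}|A+B|^2\geq0 .
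\end{equation}
Moreover,
\begin{equation}\label{L2}
\sum_{i<j}\ip{X_i}{X_j}-\tfrac43\sum_i\ip G{X_i}=-\tfrac43|G|^2-\tfrac13|B|^2 .
\end{equation}
\end{lem}

\begin{proof}
The middle expression in \eqref{L} equals $\frac43|A|^2+\frac43|B|^2-\frac13\ip AB$. We compare it with $L$ coefficient by coefficient.

With $x=\cos t_i$, the coefficient of $|X_i|^2$ in $L$ is
$$\sin^2t_i\Big(-\tfrac43(2x^2-x-1)+8x^2-2x\Big)=\sin^2t_i\Big(\tfrac43+\tfrac{16}3x^2-\tfrac23x\Big).$$
This is $\frac43\sin^2t_i+\frac43\sin^22t_i-\frac13\sin t_i\sin2t_i$, as it should be.

Now let $i<j$, let $k$ be the third index, and put $a=t_k$. Then $\{t_i,t_j\}=\{a\pm\frac{2\pi}3\}$ modulo $2\pi$. Write $[f_1,f_2]=f_1(t_i)f_2(t_j)+f_1(t_j)f_2(t_i)$, and let $C_m(t)=\cos mt$, $S_m(t)=\sin mt$. The product formulas give
\begin{align*}
[c,1]&=\cos a-\cos2a, & [S_1,S_1]&=-\tfrac12-\cos2a,\\
[C_1,C_2]&=\cos a-\tfrac12\cos3a, & [S_1,S_2]&=\cos a+\tfrac12\cos3a,\\
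[C_2,C_2]&=-\tfrac12+\cos4a, & [S_2,S_2]&=-\tfrac12-\cos4a .
\end{align*}
Since $S_1^2=\frac12(1-C_2)$ and $c'=S_1-2S_2$, the coefficient of $\ip{X_i}{X_j}$ in $L$ is
\begin{align*}
&\tfrac43[c,1]+\tfrac23[C_2,C_2]-\tfrac23[C_1,C_2]+2[S_2,S_2]-[S_1,S_2]\\
&\qquad=-\tfrac43-\tfrac13\cos a-\tfrac43\cos2a-\tfrac16\cos3a-\tfrac43\cos4a\\
&\qquad=\tfrac43[S_1,S_1]+\tfrac43[S_2,S_2]-\tfrac13[S_1,S_2].
\end{align*}
This proves \eqref{L}.

For \eqref{L2}, put $y_i=\sin t_i$. On both sides, $|X_i|^2$ has coefficient $-\frac43y_i^2$. The coefficient of $\ip{X_i}{X_j}$ is $1-\frac43(y_i^2+y_j^2)$ on the left, and $-\frac83y_iy_j\cos(t_i-t_j)=\frac43y_iy_j$ on the right. These agree, because $\sum y_i=0$ and $\sum y_i^2=\frac32$ imply $y_i^2+y_iy_j+y_j^2=\frac34$.
\end{proof}

\section{Proof of Theorem \ref{main} and its corollaries}

From now on $(i,j,k)$ is a cyclic permutation of $(1,2,3)$, and $\Delta=\dv\nabla$.

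We begin with the structure equations. Let $\theta_1,\dots,\theta_4$ be a local oriented orthonormal coframe, with volume form $\Omega$ and connection forms given by $\nabla\theta_a=\sum_b\theta_{ab}\otimes\theta_b$. Then
$$d\theta_{ab}=\sum_e\theta_{ae}\wedge\theta_{eb}-\mathcal R(\theta_a\wedge\theta_b),$$
where $\mathcal R$ is the curvature operator. Its block from $\Lambda^+$ to $\Lambda^+$ is $W^++\frac s{12}$. Put
\begin{equation}\label{frame}
\begin{aligned}
\omega_1&=\theta_1\wedge\theta_2+\theta_3\wedge\theta_4, &\qquad \alpha_1&=\theta_{12}+\theta_{34},\\
\omega_2&=\theta_1\wedge\theta_3+\theta_4\wedge\theta_2, & \alpha_2&=\theta_{13}+\theta_{42},\\
\omega_3&=\theta_1\wedge\theta_4+\theta_2\wedge\theta_3, & \alpha_3&=\theta_{14}+\theta_{23}.
\end{aligned}
\end{equation}
Substitution gives
\begin{equation}\label{str}
\nabla\omega_i=\alpha_k\otimes\omega_j-\alpha_j\otimes\omega_k,\qquad
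d\alpha_i=-\alpha_j\wedge\alpha_k-\mathcal R(\omega_i).
\end{equation}
Define $J_i$ by $\omega_i=\ip{J_i\,\cdot}{\cdot}$, so that $J_i^2=-1$ and $J_iJ_j=J_k=-J_jJ_i$. For $1$-forms $\beta,\gamma$ one has
\begin{equation}\label{wedge}
\beta\wedge\gamma\wedge\omega_i=\ip{J_i\beta^\sharp}{\gamma^\sharp}\,\Omega,\qquad
\beta\wedge\omega_i=-\iota_{J_i\beta^\sharp}\Omega .
\end{equation}
Set $X_i:=-J_i\alpha_i^\sharp$. Then $\alpha_i^\sharp=J_iX_i$, and \eqref{wedge} yields
\begin{equation}\label{X}
\alpha_i\wedge\omega_i=\iota_{X_i}\Omega,\qquad \alpha_i\wedge\alpha_j\wedge\omega_k=\ip{X_i}{X_j}\,\Omega .
\end{equation}

Call a smooth frame \emph{admissible} if $W^+\omega_i=\lambda_i\omega_i$ for each $i$. When computing in such a frame, we do not require the $\lambda_i$ to be ordered. Admissible frames exist near every point of the open dense set where the number of distinct eigenvalues is locally constant.

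\begin{lem}\label{lem2}
If $\delta W^+=0$, then in every admissible frame
\begin{align}
\dv X_i&=-2\lambda_i-\tfrac s6+\ip{X_i}{X_j}+\ip{X_i}{X_k}-\ip{X_j}{X_k},\label{divX}\\
\nabla\lambda_i&=\mu_jX_j-\mu_kX_k,\qquad\text{where }\mu_i:=\lambda_j-\lambda_k.\label{grad}
\end{align}
\end{lem}

\begin{proof}
By \eqref{str},
$$d(\alpha_i\wedge\omega_i)=-\mathcal R(\omega_i)\wedge\omega_i-\alpha_j\wedge\alpha_k\wedge\omega_i+\alpha_k\wedge\alpha_i\wedge\omega_j+\alpha_i\wedge\alpha_j\wedge\omega_k .$$
Since $\mathcal R(\omega_i)\wedge\omega_i=2(\lambda_i+\frac s{12})\Omega$, formula \eqref{divX} follows from \eqref{X}.

View $2W^+=\sum_i\lambda_i\,\omega_i\otimes\omega_i$ as a $2$-form with values in $\Lambda^+$. It is self-dual, so $\delta W^+=0$ is equivalent to $d^\nabla W^+=0$. The $\omega_i$-component of this equation reads
$$d\lambda_i\wedge\omega_i+\mu_k\,\alpha_k\wedge\omega_j+\mu_j\,\alpha_j\wedge\omega_k=0 .$$
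By \eqref{wedge}, this means $J_i\nabla\lambda_i+\mu_kJ_jJ_kX_k+\mu_jJ_kJ_jX_j=0$, which is \eqref{grad}.
\end{proof}

Next, put
$$\rho=\sqrt{\tfrac23}\,|W^+|,\qquad u=\rho^{1/3}.$$
Where $W^+\neq0$, polar coordinates in the plane $\sum\lambda_i=0$ provide, in an admissible frame, a local smooth function $t$ with
$$\lambda_i=\rho\cos t_i,\qquad \mu_i=\sqrt3\,\rho\sin t_i .$$
The function
\begin{equation}\label{cos}
\cos3t=3\sqrt6\,\det W^+/|W^+|^3
\end{equation}
is smooth on all of $\{W^+\neq0\}$. It equals $1$ exactly when the eigenvalues are $\rho,-\frac\rho2,-\frac\rho2$. It equals $-1$ exactly when they are $\frac\rho2,\frac\rho2,-\rho$.

The following $3$-form takes the place of the form $\psi$ of \cite{dB90,TWY20}:
$$\psi:=\rho^{-4/3}\sum_i(\lambda_i-\rho)(2\lambda_i+\rho)\,\alpha_i\wedge\omega_i .$$
Since $c_i=(\cos t_i-1)(2\cos t_i+1)$, we have $\psi=\iota_V\Omega$, where $V$ is the first of the two vector fields
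$$V:=u^2\sum_ic_iX_i,\qquad V':=u^2\sum_i(c_i-2)X_i .$$

\begin{lem}\label{lem3}
Suppose $\delta W^+=0$ and $W^+\neq0$. In every admissible frame, with $A,B$ as in \eqref{ABG},
\begin{align}
\dv V&=u^2\Big(3\rho(1-\cos3t)+\tfrac34|A-B|^2+\tfrac7{12}|A+B|^2\Big),\label{key}\\
\dv V'&=\dv V+su^2+6|\nabla u|^2+\tfrac23u^2|B|^2 .\label{key2}
\end{align}
\end{lem}

\begin{proof}
We have $\nabla\lambda_i=\cos t_i\,\nabla\rho-\rho\sin t_i\,\nabla t$. Multiply by $\cos t_i$, respectively $\sin t_i$, and sum over $i$. By \eqref{grad},
\begin{align*}
\tfrac32\nabla\rho&=\sum_i\mu_i(\cos t_k-\cos t_j)X_i=-3\rho\,G,\\
-\tfrac32\rho\nabla t&=\sum_i\mu_i(\sin t_k-\sin t_j)X_i=\tfrac32\rho\,B .
\end{align*}
Therefore
\begin{equation}\label{ut}
\nabla(u^2)=-\tfrac43u^2G,\qquad \nabla t=-B .
\end{equation}
Together with \eqref{divX}, this gives
\begin{align*}
u^{-2}\dv V={}&-\sum_ic_i\big(2\lambda_i+\tfrac s6\big)-\sum_i\ip{\tfrac43c_iG+c'(t_i)B}{X_i}\\
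&+\sum_i(c_i+c_j-c_k)\ip{X_i}{X_j}.
\end{align*}
By \eqref{sums}, the first term is $3\rho(1-\cos3t)$, and $c_i+c_j-c_k=2(c_i+c_j)$. So the other two terms add up to $L$, and \eqref{key} follows from \eqref{L}.

In the same way, \eqref{divX}, \eqref{ut} and \eqref{L2} give
$$\dv\Big(u^2\sum_iX_i\Big)=-u^2\Big(\tfrac s2+\tfrac43|G|^2+\tfrac13|B|^2\Big).$$
As $|\nabla u|^2=\frac49u^2|G|^2$, this proves \eqref{key2}.
\end{proof}

The $X_i$ may be unbounded near a point where two eigenvalues meet. The next lemma shows that the weights compensate for this.

\begin{lem}\label{lem4}
On the open set where the largest eigenvalue of $W^+$ is simple, there is a smooth vector field that equals $V$ in every admissible frame. The same holds for $V'$ on the open set where the smallest eigenvalue is simple.
\end{lem}

\begin{proof}
Take any frame \eqref{frame}, admissible or not. Let $(K_{ij})$ be the matrix of the commutator $[W^+,\nabla W^+]$; it is a skew-symmetric matrix of $1$-forms. Two triples $(\omega_1,\omega_2,\omega_3)$ differ by an element of $SO(3)$. Hence
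$$\Theta:=K_{23}\otimes\omega_1+K_{31}\otimes\omega_2+K_{12}\otimes\omega_3$$
is a globally defined smooth $1$-form with values in $\Lambda^+$. In an admissible frame, \eqref{str} gives $(\nabla W^+)_{jk}=\mu_i\alpha_i$. Thus
$$\Theta=\sum_i\mu_i^2\,\alpha_i\otimes\omega_i=3\sum_i(\rho^2-\lambda_i^2)\,\alpha_i\otimes\omega_i .$$

Where the largest eigenvalue is simple, $\rho$ is positive and $-\rho$ is not an eigenvalue. So the endomorphism
$$P:=-\tfrac13\rho^{-4/3}(2W^++\rho)(\rho+W^+)^{-1}$$
is smooth there. Apply $P$ to the values of $\Theta$, and then apply the map $\beta\otimes\omega\mapsto\beta\wedge\omega$. The result is a smooth $3$-form, and it equals $\psi=\iota_V\Omega$ in every admissible frame.

Where the smallest eigenvalue is simple, $\rho$ is positive and is not an eigenvalue. Since $\rho^2(c_i-2)=(2\lambda_i-3\rho)(\rho+\lambda_i)$, the same construction with
$$P':=\tfrac13\rho^{-4/3}(2W^+-3\rho)(\rho-W^+)^{-1}$$
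produces $\iota_{V'}\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) By Lemma \ref{lem4}, $V$ is smooth on $M$. By \eqref{key},
\begin{equation}\label{ineq}
\dv V\geq3\rho^{5/3}(1-\cos3t)\geq0
\end{equation}
on a dense set, and hence everywhere by continuity. Stokes' formula gives $\int_Md\psi=0$, which forces $\cos3t\equiv1$. That is, $\lambda_1=\rho$ and $\lambda_2=\lambda_3=-\frac\rho2$.

Derdzi\'nski's theorem now shows that $h=(24|W^+|^2)^{1/3}g=(6\rho)^{2/3}g$ is locally K\"ahler. Its K\"ahler form $\pm(6\rho)^{2/3}\omega_1$ is globally defined on $M$ or on a double cover. The corresponding eigenvalue of $W^+_h$ is $s_h/6$. By conformal invariance it is also $(6\rho)^{-2/3}\rho$. Hence $s_h=(6\rho)^{1/3}>0$ and $g=s_h^{-2}h$.

(b) Now $V'$ is smooth on $M$, and $\cos3t<1$ everywhere. By Lemma \ref{lem3} and continuity,
$$\dv V'\geq3\rho^{5/3}(1-\cos3t)+su^2+6|\nabla u|^2 .$$
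Integration gives $\int_M(6|\nabla u|^2+su^2)<0$, so the Yamabe constant is negative.
\end{proof}

We record what Lemma \ref{lem2} says when $\lambda_1=\rho>0$ and $\lambda_2=\lambda_3$ on all of $M$. In this case $\mu_1=0$ and $\mu_3=-\mu_2=\frac32\rho$, so \eqref{grad} gives
\begin{equation}\label{X23}
X_2=X_3=-\nabla\log u .
\end{equation}
Equation \eqref{divX} with $i=2$ becomes $\dv X_2=\rho-\frac s6+|X_2|^2$. Equivalently,
\begin{equation}\label{lap}
\Delta u=\big(\tfrac s6-\rho\big)u .
\end{equation}
We shall also need the Weitzenb\"ock formula for $\delta W^+=0$ (\cite{Der83}, \cite[16.73]{Bes87}):
\begin{equation}\label{weitz}
\Delta|W^+|^2=2|\nabla W^+|^2+s|W^+|^2-36\det W^+ .
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor1}]
Assume (i). By Theorem \ref{main}(a), equation \eqref{lap} holds. Integrating it shows that the constant $s$ is positive, which gives (ii).

Moreover, $g$ is Hermitian on $M$ or on a double cover. By LeBrun's theorem \cite{LeB12}, a Hermitian Einstein metric on a compact complex surface is either K\"ahler--Einstein or homothetic to the Page or Chen--LeBrun--Weber metric. As $s>0$, the surface is del Pezzo in each case. This gives (iii).

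Each metric in (iii) is conformal to a K\"ahler metric of positive scalar curvature \cite{LeB12,CLW08}, so (iii) implies (i).

Finally, assume (ii). The Yamabe constant is nonnegative, so by Theorem \ref{main}(b) neither $\lambda_2$ nor $\lambda_3$ can be simple everywhere. Thus (i) holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The signature of $W^++\frac s{12}$ is constant, and is either $(+,-,-)$ or $(+,+,+)$.

In the first case $\lambda_1>-\frac s{12}>\lambda_2$, so Theorem \ref{main}(a) applies. Then $\lambda_2=-\frac\rho2$, and therefore $\frac s6<\rho$. By \eqref{lap}, $\Delta u<0$ everywhere, which is impossible on a closed manifold.

The second case is standard. Here $s>0$ and $\lambda_1=-\lambda_2-\lambda_3<\frac s6$. Also $36\det W^+\leq9\lambda_1^3\leq6\lambda_1|W^+|^2$. Integrating \eqref{weitz} gives $\int_M(s-6\lambda_1)|W^+|^2\leq0$, so $W^+\equiv0$. By Hitchin's theorem \cite[13.30]{Bes87}, a closed oriented Einstein manifold with $W^+=0$ and $s>0$ is $S^4$ or $\overline{\mathbb{CP}}{}^2$ with a standard metric.
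\end{proof}

\section{Proof of Propositions \ref{prop1} and \ref{prop2}}

\begin{proof}[Proof of Proposition \ref{prop1}]
Let $U=\{W^+\neq0\}$. By (i) and \eqref{cos}, $\cos3t$ stays away from $-1$ on $U$. Hence $V$ is smooth on $U$ and satisfies \eqref{ineq} there.

The identity $c_i=\tan\frac{3t}2\,(\sin t_i-\sin2t_i)$ shows that $V=u^2\tan\frac{3t}2\,(A-B)$ in admissible frames. By \eqref{key} and continuity, there is a constant $C$ with $|V|^2\leq Cu^2\dv V$ on $U$. Let $\chi$ be a Lipschitz function with compact support in $U$. Then $\int\chi^2\dv V=-2\int\chi\ip{\nabla\chi}V$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{cacc}
\int_U\chi^2\dv V\leq4C\int_Mu^2|\nabla\chi|^2 .
\end{equation}

We claim that \eqref{cacc} holds for every Lipschitz $\chi$ with compact support in $M$. When $\delta W^+=0$, one has the refined Kato inequality $|\nabla W^+|^2\geq\frac53\big|\nabla|W^+|\big|^2$ on $U$ (\cite{GL99,Gur00}). Combined with \eqref{weitz}, it gives $\Delta u\geq-C_1u$ on $U\cap\operatorname{supp}\chi$, for some $C_1>0$. Multiply this by $\chi^2(u-\varepsilon)_+$ and integrate by parts. For every $\varepsilon>0$ we obtain
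$$\int_{\{u>\varepsilon\}}\chi^2|\nabla u|^2\leq2C_1\int_M\chi^2u^2+4\int_Mu^2|\nabla\chi|^2 .$$
Hence $\chi^2|\nabla u|^2$ is integrable on $U$. The function $\zeta_\varepsilon=\min\{1,(u-\varepsilon)_+/\varepsilon\}$ then satisfies
$$\int_M\chi^2u^2|\nabla\zeta_\varepsilon|^2\leq4\int_{\{\varepsilon<u<2\varepsilon\}}\chi^2|\nabla u|^2\longrightarrow0\qquad(\varepsilon\to0).$$
Applying \eqref{cacc} to $\chi\zeta_\varepsilon$ and letting $\varepsilon\to0$ proves the claim.

Now let $r$ be the distance from the center in (ii). Take $\chi=1$ on $B_R$, $\chi=2-\log r/\log R$ on $B_{R^2}\setminus B_R$, and $\chi=0$ elsewhere. Summing (ii) over dyadic annuli shows that the right side of \eqref{cacc} is $O(1/\log R)$. Letting $R\to\infty$, we get $\dv V=0$ on $U$. By \eqref{ineq}, $\lambda_2=\lambda_3$ on $U$, and this is trivially true outside $U$.

If $g$ is Einstein, Derdzi\'nski's theorem gives $U=\emptyset$ or $U=M$. In the latter case we conclude as in the proof of Theorem \ref{main}(a).
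\end{proof}

\begin{proof}[Proof of Proposition \ref{prop2}]
Order the eigenvalues of the Codazzi tensor, and choose a local oriented orthonormal coframe $\theta_1,\dots,\theta_4$ of corresponding eigenvectors. It is smooth, and unique up to an even number of sign changes.

By the theorem of Derdzi\'nski and Shen \cite{DS83}, the exterior product of two eigenspaces of a Codazzi tensor is invariant under $\mathcal R$. So $\mathcal R(\theta_a\wedge\theta_b)=R_{ab}\,\theta_a\wedge\theta_b$ for certain functions $R_{ab}$. Consequently the frame is admissible, and both $W^+$ and $W^-$ have the eigenvalues
$$\tfrac12(R_{12}+R_{34})-\tfrac s{12},\qquad\tfrac12(R_{13}+R_{24})-\tfrac s{12},\qquad\tfrac12(R_{14}+R_{23})-\tfrac s{12}.$$
It is therefore enough to show that $W^+\equiv0$.

The sign changes leave each $\lambda_i$ and each $\alpha_i\wedge\omega_i$ unchanged. Thus $\lambda_i$ and $X_i$ are smooth on all of $M$. Along any curve, \eqref{grad} is a homogeneous linear system for the $\lambda_i$. So $W^+$ vanishes either everywhere or nowhere.

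Suppose that it vanishes nowhere. Then $V$ is smooth on $M$, and integrating \eqref{key} gives $\cos3t\equiv1$. After a cyclic relabeling, $\lambda_1=\rho$ and $\lambda_2=\lambda_3=-\frac\rho2$ on $M$. By \eqref{divX},
$$\dv(X_1-X_2)=-3\rho+2\ip{X_1-X_2}{X_3}.$$
In view of \eqref{X23}, this says that
$$\dv\big(u^2(X_1-X_2)\big)=-3\rho u^2<0,$$
which contradicts Stokes' formula. Hence $W^+=W^-=0$.
\end{proof}

\end{document}
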